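\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\dot H^s}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Global wellposedness and scattering for the focusing energy-supercritical cubic Schr\"odinger equation with bounded critical norm in the radial case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing cubic Schr\"odinger equation $iu_t+\Delta u+|u|^2u=0$ in dimensions $d\geq6$, where it is energy-supercritical. We show that every radial maximal-lifespan solution that stays bounded in the critical space $\dot H^{d/2-1}$ is global and scatters. The bound may be arbitrarily large. In particular, the critical norm is unbounded at every radial singularity. The proof combines a minimal blowup solution with a virial identity of third order, which is coercive for solutions of any size.
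\end{abstract}

\begin{center}
\begin{minipage}{120mm}
{\small {\bf Key Words:} Focusing, Energy-supercritical, Radial, Critical norm, Virial identity, Scattering.}\\
{\small {\bf AMS Classification:} 35Q55, 35B40, 35B44.}
\end{minipage}
\end{center}

\section{Introduction}
The cubic Schr\"odinger equation is the basic envelope model for weakly nonlinear dispersive waves, and its focusing version describes wave collapse \cite{SS}. This paper concerns the problem
\begin{equation}\label{nls}
\left\{\aligned iu_t+\Delta u+|u|^2u&=0\quad\text{in }\R\times\R^d,\\ u(0)&=u_0.\endaligned\right.
\end{equation}
The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the norm of $\Hs(\R^d)$, where from now on
$$s=\frac d2-1.$$
If $d\geq5$, then $s>1$ and (\ref{nls}) is called energy-supercritical. Neither the mass nor the energy controls the critical norm. We write $F(u)=|u|^2u$ and $q=\frac{2(d+2)}d$.

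\begin{definition}[Solutions]
A solution of (\ref{nls}) on an interval $I$ is a function $u\in C(I;\Hs)$ such that $u\in L^{d+2}_{t,x}$ and $|\nabla|^su\in L^q_{t,x}$ on every compact subinterval, and
$$u(t)=e^{i(t-t_0)\Delta}u(t_0)+i\int_{t_0}^te^{i(t-t')\Delta}F(u(t'))\,dt',\qquad t,t_0\in I.$$
It has maximal lifespan if it admits no proper extension, and it is global if $I=\R$. Its scattering size is
$$S_I(u)=\int_I\int_{\R^d}|u|^{d+2}\,dx\,dt.$$
\end{definition}

\begin{definition}[Blow up]
A solution blows up forward in time if $S_{[t_0,\sup I)}(u)=\infty$ for some $t_0\in I$. Backward blowup is defined in the same way.
\end{definition}

The local theory is a contraction argument based on (\ref{str}) and (\ref{tri}) below, and it does not depend on the sign of the nonlinearity. See \cite{CW} and \cite[Section 3]{KV2}.

\begin{theorem}[Local well-posedness]\label{lwp}
Let $d\geq5$. Each $u_0\in\Hs$ generates a unique maximal-lifespan solution $u$. Its lifespan $I$ is open, and $u$ is radial if $u_0$ is. Moreover:
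\begin{itemize}
\item (Strichartz bounds) If $J\subset I$, $\sup_J\|u\|_{\Hs}\leq A$ and $S_J(u)\leq L$, then
$$\||\nabla|^su\|_{L^q(J\times\R^d)}+\||\nabla|^sF(u)\|_{L^{q'}(J\times\R^d)}\leq C(A,L).$$
\item (Scattering) If $u$ does not blow up forward in time, then $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hs$ as $t\to\infty$. The same holds backward in time.
\item (Small data) There is $\eta_0>0$ such that $\|u_0\|_{\Hs}\leq\eta_0$ implies $I=\R$, $\sup_t\|u(t)\|_{\Hs}\leq2\|u_0\|_{\Hs}$ and
$\|u\|_{L^{d+2}_{t,x}}+\||\nabla|^su\|_{L^q_{t,x}}\lesssim\|u_0\|_{\Hs}$.
\item (Regularity and continuity) If $u_0\in H^k$ with $k\geq s$, then $u\in C(I;H^k)$. If $u_0^{(n)}\to u_0$ in $H^s$ and $K\subset I$ is compact, then the corresponding solutions exist on $K$ for large $n$ and converge to $u$ in $C(K;H^s)$.
\end{itemize}
\end{theorem}

For $d\leq3$ equation (\ref{nls}) has standing waves, and for $d=4$ it has the stationary solution $W\in\dot H^1$. These solutions are bounded in the critical space and do not scatter. For $d\geq5$ the Pohozaev identity rules out localized solutions of this kind, and one is led to the following statement.

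\begin{conjecture}\label{cj}
Let $d\geq5$. Every solution of (\ref{nls}) with $A=\sup_I\|u\|_{\Hs}<\infty$ satisfies $S_I(u)\leq C(A)<\infty$.
\end{conjecture}

For defocusing equations this is known as the critical norm conjecture. Kenig and Merle \cite{KM2} proved it for the cubic equation on $\R^3$. In the supercritical range, Killip and Visan \cite{KV2} treated the cubic equation and some other powers for $d\geq5$. The cases $d=3,4$ were studied in \cite{DMMZ,LZ,MMZ,Mu}. Some a priori bound is necessary even there, since defocusing supercritical solutions can blow up \cite{BCGS,MRRS}. These scattering proofs end with a Morawetz inequality, which needs the defocusing sign.

For focusing equations, the scattering results require a bound on the size of the solution. In the energy-critical case, Kenig and Merle \cite{KM1} proved scattering below the ground state for radial data in dimensions $3\leq d\leq5$. The symmetry was removed by Killip and Visan \cite{KV1} for $d\geq5$, by Dodson \cite{Do} for $d=4$, and by Su and Zhao \cite{SZ} for $d=3$. Miao, Xu and Zhao \cite{MXZ} proved the radial theorem for the equation of fourth order. In each case the ground state gives the virial identity its sign.

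Much less is known for focusing supercritical equations. Merle, Rapha\"el and Rodnianski \cite{MRR} constructed radial type II blowup solutions for suitable odd powers in dimensions $d\geq11$. Their critical norm grows like $|\log(T-t)|^{1/2}$, so it only just fails to be bounded. Merle and Rapha\"el \cite{MR} proved that the critical norm of radial blowup solutions diverges, but their argument uses energy-subcriticality. For focusing supercritical wave equations, radial versions of Conjecture \ref{cj} are due to Duyckaerts, Kenig and Merle \cite{DKM} and to Dodson and Lawrie \cite{DL}. Those proofs rely on finite speed of propagation. To our knowledge, no case of the conjecture was known for a focusing energy-supercritical Schr\"odinger equation.

We prove it for radial solutions in dimensions six and higher.

\begin{theorem}[Spacetime bounds]\label{main}
Let $d\geq6$ and let $u:I\times\R^d\to\mathbb C$ be a radial solution of (\ref{nls}) with $A=\sup_{t\in I}\|u(t)\|_{\Hs}<\infty$. Then
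$$\int_I\int_{\R^d}|u(t,x)|^{d+2}\,dx\,dt\leq C(A)<\infty.$$
\end{theorem}

Applying this on $[t_0,\sup I)$ and using Theorem \ref{lwp} gives a dichotomy.

\begin{corollary}
Let $d\geq6$ and let $u$ be a radial maximal-lifespan solution of (\ref{nls}). Either $\sup I=\infty$ and $u$ scatters forward in time, or
$$\limsup_{t\to\sup I}\|u(t)\|_{\Hs}=\infty.$$
\end{corollary}

The strategy is that of Miao, Xu and Zhao \cite{MXZ}, which goes back to \cite{KM1,KV1}. One minimizes the supremum in time of a non-conserved critical norm over all blowup solutions, shows that minimizers are almost periodic, sorts them into enemies, and excludes these with a truncated virial identity. Here there is no ground state and no energy trapping, and the usual virial has no sign. We use instead a virial built on the density
$$\im(\bar u_ru_{rr})-\tfrac32|u|^2\im(\bar uu_r).$$
In one dimension this is the conserved density that follows the energy in the hierarchy of Zakharov and Shabat \cite{ZS}. In dimension $d$, the weight $|x|^{(d-1)/3}$ cancels the sextic terms that have no sign. After a multiple of a classical virial is added, the time derivative is a sum of squares for every $d\geq6$; see (\ref{sos}). Virial identities above the level of the momentum have been used before for the generalized KdV equation, notably by Tao \cite{T2}.

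Our compactness argument is a variant of the profile decompositions of \cite{BG,Ke} that uses only weak limits. Lemma \ref{neg} adapts the negative regularity argument of Killip and Visan \cite{KV1,KV2}, and Theorem \ref{finite} follows \cite{KV2}. We give full proofs, since \cite{KV2} treats the defocusing equation. We do not settle Conjecture \ref{cj} for $d=5$ (see Remark \ref{five}) or without symmetry.

Section 2 fixes the notation, and Section 3 contains the virial identity. Section 4 is devoted to concentration compactness. In Section 5 we construct almost periodic solutions, and in Section 6 we reduce them to two enemies. Both are excluded in Section 7.

\section{Notations}
From now on $d\geq6$, all solutions are radial, and $r=|x|$. We write $X\lesssim Y$ for $X\leq CY$. In Sections 2--6 the constant depends only on $d$ unless indicated otherwise. In Section 7 it may depend on the solution. The norm of $L^p(\R^d)$ is $\|\cdot\|_p$, and an unmarked integral is taken over $\R^d$.

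Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[\frac{11}{10},\infty)$. For $N\in2^\Z$, the operator $P_{\leq N}$ has symbol $\chi(|\xi|/N)$. We set $P_N=P_{\leq N}-P_{\leq N/2}$, $P_{>N}=1-P_{\leq N}$ and $u_N=P_Nu$, and similarly for $u_{\leq N}$ and $u_{>N}$. The letters $M,N$ always denote dyadic numbers.

We use the Sobolev embedding $\Hs\subset L^d$ and Bernstein's inequalities freely. Combined with the dispersive estimate, the latter give
\begin{equation}\label{disp}
\|e^{it\Delta}P_Nf\|_p\lesssim\min\{N^{2\gamma},|t|^{-\gamma}\}\|f\|_{p'},\qquad\gamma=\frac d2-\frac dp,\quad2\leq p\leq\infty.
\end{equation}
If $(i\partial_t+\Delta)u=G$, the Strichartz estimates \cite{KT} give
\begin{equation}\label{str}
\||\nabla|^su\|_{L^\infty_tL^2_x\cap L^q_{t,x}}+\|u\|_{L^{d+2}_{t,x}}\lesssim\|u(t_0)\|_{\Hs}+\||\nabla|^sG\|_{L^{q'}_{t,x}}.
\end{equation}
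The fractional Leibniz rule gives
\begin{equation}\label{tri}
\||\nabla|^s(f_1f_2f_3)\|_{L^{q'}_{t,x}}\lesssim\sum_{k=1}^3\||\nabla|^sf_k\|_{L^q_{t,x}}\prod_{l\neq k}\|f_l\|_{L^{d+2}_{t,x}}.
\end{equation}
Radial functions obey Strauss' inequality \cite{St},
\begin{equation}\label{strauss}
r^{d-1}|f(x)|^2\lesssim\|f\|_2\|\nabla f\|_2.
\end{equation}
Put $\beta_M(f)=M^{-1}\|f_M\|_\infty$. For radial $f$, Bernstein's inequality and (\ref{strauss}) give
\begin{equation}\label{radb}
\beta_M(f)\lesssim\|f_M\|_{\Hs},\qquad M^{-1}|f_M(x)|\lesssim(M|x|)^{-\frac{d-1}2}\|f\|_{\Hs}.
\end{equation}

\section{A virial identity of third order}
Throughout this section
$$m=\frac{d-4}3\geq\frac23,\qquad\text{so that}\quad d-1=3(m+1).$$
Our goal is the following estimate. Its smallness assumption is no restriction for solutions bounded in $H^1$, since it can be arranged by scaling.

\begin{theorem}[Morawetz estimate]\label{mor}
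There is $\varepsilon_0>0$ such that every radial solution $u\in C(I;H^s)$ with $\sup_I\|u\|_{H^1}\leq\varepsilon_0$ satisfies
$$\int_I\int\frac{r^{m-4}}{(1+r)^m}|u|^2\,dx\,dt\lesssim\sup_I\big(\|u\|_{H^2}^2+\|u\|_6^3\|\nabla u\|_2\big).$$
\end{theorem}

Until the last step we assume that $u\in C(I;H^k)$ for all $k$. Define
$$\rho=|u|^2,\qquad Z=\Delta u+\rho u=-iu_t,$$
$$j=\im(\bar uu_r),\qquad g=\re(\bar uZ),\qquad h=\re(\bar u_rZ).$$
For a function $a(r)$ let $\dv a=a'+\frac{d-1}ra$, so that $\int af_r=-\int f\dv a$. The equation and the relation $\rho u_r=(\frac12\rho_r+ij)u$ give
\begin{equation}\label{laws}
\rho_t=-2\im(\bar uZ)=-2\dv j,\qquad j_t=g_r-2h,\qquad2\rho h=\rho_rg-\rho_tj.
\end{equation}
The definition of $Z$ gives
\begin{equation}\label{gh}
g=\tfrac12\Delta\rho-|u_r|^2+\rho^2,\qquad h=\tfrac12\partial_r|u_r|^2+\tfrac{d-1}r|u_r|^2+\tfrac14\partial_r(\rho^2).
\end{equation}
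We consider the functionals
$$\mathcal A_w=\int w\big(\im(\bar u_rZ)-\tfrac12\rho j\big),\qquad\mathcal B_a=\int aj.$$
The weights are smooth on $(0,\infty)$, with $l$-th derivatives of size $O(r^{-l})$. Since $d\geq6$, no integration by parts below produces a boundary term at the origin.

\begin{lemma}[Virial identities]\label{vir}
Let $c_w=w''-\frac{d-1}rw'+\frac{d-1}{r^2}w$. Then
\begin{align*}
\frac d{dt}\mathcal A_w&=\int2w'|Z|^2+2\Big(\frac{d-1}rw-w'\Big)j^2+\frac12\Big(\frac{d-1}rw-3w'\Big)\rho g+c_wh,\\
\frac d{dt}\mathcal B_a&=-\int2ah+(\dv a)g.
\end{align*}
\end{lemma}
\begin{proof}
The second identity follows from (\ref{laws}). For the first, $u_t=iZ$ and $Z_t=i(\Delta Z+\rho Z)+\rho_tu$ give
$$\frac d{dt}\int w\im(\bar u_rZ)=\int-w\re(\bar Z_rZ)+\re\big(\Delta(w\bar u_r)Z\big)+w\rho h-w\rho_tj.$$
For radial functions,
$$\Delta(wu_r)=w(\Delta u)_r+2w'\Delta u+c_wu_r.$$
Substituting $\Delta u=Z-\rho u$, we obtain
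\begin{equation}\label{v1}
\frac d{dt}\int w\im(\bar u_rZ)=\int2w'|Z|^2-w\rho_rg-2w'\rho g+c_wh-w\rho_tj.
\end{equation}
Next, by (\ref{laws}) and an integration by parts,
\begin{equation}\label{v2}
\begin{aligned}
\frac d{dt}\int w\rho j&=\int w\rho_tj+w\rho g_r-2w\rho h\\
&=\int2w\rho_tj-2w\rho_rg-(\dv w)\rho g.
\end{aligned}
\end{equation}
We subtract half of (\ref{v2}) from (\ref{v1}). The terms $w\rho_rg$ cancel, and it remains to note that
$$-2\int w\rho_tj=4\int wj\Big(j_r+\frac{d-1}rj\Big)=2\int\Big(\frac{d-1}rw-w'\Big)j^2.\qedhere$$
\end{proof}

We now choose the weights. Let $\zeta>0$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and to $r^{-m-2}$ for large $r$. Set
$$w(r)=\frac12\int_0^r\tau^m\zeta(\tau)\,d\tau,\qquad a(r)=\frac{2-3m}2\,r^{m-1}\chi(r/2),$$
$$b(r)=\Big(\frac r{1+r}\Big)^{m+1}.$$
All three are bounded, because $a=0$ for $d=6$ and $m\geq1$ for $d\geq7$. Since $\zeta$ is nonincreasing, $rw'\leq(m+1)w$. Hence the coefficient of $j^2$ in Lemma \ref{vir} is nonnegative.

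\begin{lemma}[Coercivity near the origin]\label{inner}
If $r^2\rho\leq1$ for $r\geq1$, then
\begin{align*}
\frac d{dt}(\mathcal A_w+\mathcal B_a)\geq{}&c_0\int_{r\leq1}\big(r^{m-4}\rho+r^{m-2}\rho^2\big)\\
&-C_0\int_{r\geq1}\big(r^{-2}|u_r|^2+r^{-4}\rho\big)
\end{align*}
for some $c_0,C_0>0$.
\end{lemma}
\begin{proof}
Let $e$ be the sum of the two integrands in Lemma \ref{vir}, and let
$$E=\int_{r\geq1}\big(r^{-2}|u_r|^2+r^{-4}\rho\big).$$
For $r\geq1$ we have $w'\sim r^{-2}$, $w\lesssim1$ and $|c_w|\lesssim r^{-2}$, and $a$ has bounded support. So in this region
\begin{align*}
e&\geq2w'|Z|^2-C|Z|\big(r^{-1}|u|^3+r^{-2}|u_r|+r^{-3}|u|\big)\\
&\geq-C\big(\rho^3+r^{-2}|u_r|^2+r^{-4}\rho\big).
\end{align*}
As $\rho^3\leq r^{-4}\rho$ there, it follows that $\int(1-\chi)e\geq-CE$.

For $r\leq2$ we have $w=\frac{r^{m+1}}{2(m+1)}$. The coefficient of $\rho g$ vanishes, $c_w=-mr^{m-1}$, and $\dv r^{m-1}=(4m+2)r^{m-2}$. Therefore
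$$e=r^m(|Z|^2+2j^2)+(2m-2)r^{m-1}h+(3m-2)(2m+1)r^{m-2}g.$$
Introduce
$$Y=r^2Z,\qquad y=ru_r+2mu,\qquad V=\int\chi r^{m-2}\rho^2,$$
and the form $\langle f_1,f_2\rangle=\re\int\chi r^{m-4}f_1\bar f_2$, with seminorm $\|\cdot\|$. Then
\begin{equation}\label{echi}
\int\chi e=\|Y\|^2+2\int\chi r^mj^2+(2m-2)\langle Y,y\rangle+(2m-1)(m+2)\langle Y,u\rangle.
\end{equation}

We write $\equiv$ for equality up to $O(E)$. This absorbs every term in which a derivative falls on $\chi$. Since $r^{m-4}dx$ is a constant multiple of $r^{4m-1}dr$, an integration by parts gives $\langle y,u\rangle\equiv0$. Consequently
$$\|ru_r\|^2\equiv\|y\|^2+4m^2\|u\|^2.$$
From (\ref{gh}) and $\Delta r^{m-2}=4m(m-2)r^{m-4}$ we get
\begin{align*}
\langle Y,u\rangle&\equiv2m(m-2)\|u\|^2-\|ru_r\|^2+V,\\
\langle Y,ru_r\rangle&\equiv(m+2)\|ru_r\|^2-(m+\tfrac12)V.
\end{align*}
In terms of $y$, these read
\begin{align}
\langle Y,u\rangle&\equiv-2m(m+2)\|u\|^2-\|y\|^2+V,\label{Yu}\\
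\langle Y,y\rangle&\equiv(2-m)\|y\|^2+(m-\tfrac12)V.\label{Yy}
\end{align}
Let $\kappa=(2m-1)(m+1)$. Completing the square in (\ref{echi}) gives
\begin{align*}
\int\chi e\equiv{}&\|Y-y+\kappa u\|^2+2\int\chi r^mj^2\\
&+2m\langle Y,y\rangle-m(2m-1)\langle Y,u\rangle-\|y\|^2-\kappa^2\|u\|^2.
\end{align*}
When (\ref{Yu}) and (\ref{Yy}) are inserted, $V$ cancels. Since
$$2m^2(m+2)-(2m-1)(m+1)^2=m^2+1,$$
we arrive at
\begin{equation}\label{sos}
\begin{aligned}
\int\chi e\equiv{}&\|Y-y+\kappa u\|^2+2\int\chi r^mj^2\\
&+(3m-1)\|y\|^2+(2m-1)(m^2+1)\|u\|^2.
\end{aligned}
\end{equation}
All coefficients are positive because $m\geq\frac23$. Thus the right side dominates $\|Y\|^2+\|y\|^2+\|u\|^2$. By (\ref{Yu}) it also dominates $V$, up to $O(E)$.
\end{proof}

The error $E$ will be absorbed by a Morawetz functional of the classical type \cite{LS}.

\begin{lemma}[Exterior estimate]\label{outer}
There are $c_1,C_1>0$ such that
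$$\frac d{dt}\mathcal B_b\geq c_1\int b'\big(|u_r|^2+r^{-2}\rho\big)-C_1\int\frac br\,\rho^2.$$
\end{lemma}
\begin{proof}
The function $U=r^{(d-1)/2}u$ solves
$$iU_t+U_{rr}-\ell r^{-2}U+\rho U=0,\qquad\ell=\frac{(d-1)(d-3)}4.$$
Moreover $\mathcal B_b=\omega\int_0^\infty b\im(\bar UU_r)\,dr$, where $\omega=|S^{d-1}|$. The one-dimensional momentum identity gives
$$\frac d{dt}\mathcal B_b=\omega\int_0^\infty\Big(2b'|U_r|^2-\frac12b'''|U|^2+\frac{2\ell b}{r^3}|U|^2\Big)dr-\frac12\int(\dv b)\rho^2.$$
Put $f=\frac12\log b'$ and $\Phi=e^fU$. Integrating by parts, we can rewrite the first integral as
$$\int_0^\infty\Big(2|\Phi_r|^2+\Big(f''+\frac{2\ell b}{r^3b'}\Big)|\Phi|^2\Big)dr.$$
Here $b'=(m+1)r^m(1+r)^{-m-2}$, so
$$f''\geq-\frac m{2r^2},\qquad\frac{2\ell b}{r^3b'}=\frac{3(3m+1)(1+r)}{2r^2}.$$
The coefficient of $|\Phi|^2$ is therefore at least $r^{-2}$. The lemma follows, since $b'r^{d-1}|u_r|^2\lesssim|\Phi_r|^2+r^{-2}|\Phi|^2$ and $\dv b\lesssim b/r$.
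\end{proof}

\begin{proof}[Proof of Theorem \ref{mor}]
Suppose first that $u$ is smooth and $\|u(t)\|_{H^1}\leq2\varepsilon_0$. By (\ref{strauss}), $r^{d-1}\rho\lesssim\varepsilon_0^2$, so Lemma \ref{inner} applies if $\varepsilon_0$ is small. Fix $K$ such that $\frac12Kc_1b'\geq(C_0+1)r^{-2}$ for $r\geq1$, and let $\mathcal M=\mathcal A_w+\mathcal B_a+K\mathcal B_b$. The two lemmas give
\begin{align*}
\mathcal M'\geq{}&c_0\int_{r\leq1}\big(r^{m-4}\rho+r^{m-2}\rho^2\big)+\int_{r\geq1}r^{-4}\rho\\
&+\frac{Kc_1}2\int b'r^{-2}\rho-KC_1\int\frac br\,\rho^2.
\end{align*}
Choose $\delta\leq1$ with $KC_1\delta^2\leq c_0$. For $r\leq\delta$ we have $b/r\leq\delta^2r^{m-2}$. For $r\geq\delta$ we have
$$\frac br\,\rho=\frac{(1+r)b'}{m+1}\,\rho\leq C(\delta)\varepsilon_0^2\,b'r^{-2}.$$
For small $\varepsilon_0$ the negative term is thus absorbed, and
$$\mathcal M'\gtrsim\int r^{m-4}(1+r)^{-m}\rho.$$
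The weights are bounded, so $|\mathcal M|\lesssim\|u\|_{H^2}^2+\|u\|_6^3\|\nabla u\|_2$. Integration in time proves the estimate for smooth solutions.

In general, fix a compact subinterval of $I$ and a time $t_0$ in it. Apply the estimate to the solutions with data $P_{\leq N}u(t_0)$, and let $N\to\infty$. Theorem \ref{lwp}, the embedding $H^s\subset H^2\cap L^6$ and Fatou's lemma give the result.
\end{proof}

\begin{remark}\label{five}
For $d=5$ we have $m=\frac13$, and the last coefficient in (\ref{sos}) is negative. This reflects the regular radial solutions of $\Delta Q+Q^3=0$, which decay like $r^{-1}$. For them, $\int r^{m-4}Q^2$ is finite exactly when $m<\frac12$.
\end{remark}

\section{Concentration compactness}
For a solution $u$ on $J$, consider the function $U(t,x,M)=M^{-1}u_M(t,x)$ on $J\times\R^d\times2^\Z$. We give this set the measure $d\nu=M^{d+2}dt\,dx$, summed over $M$, and define
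$$\Sigma_J(u)=\int|U|^4d\nu.$$
This quantity is invariant under time translations and dyadic scalings.

\begin{lemma}\label{size}
If $\sup_J\|u\|_{\Hs}\leq A$, then
$$S_J(u)\lesssim A^{d-2}\Sigma_J(u),\qquad\Sigma_J(u)\lesssim A^{4-q}\int|U|^qd\nu,$$
$$\int|U|^qd\nu\lesssim\||\nabla|^su\|_{L^q(J\times\R^d)}^q.$$
\end{lemma}
\begin{proof}
By (\ref{radb}), $|U|\lesssim A$. This gives the second bound, because $q<4$. The third is the Littlewood--Paley inequality, as $q\geq2$ and $d+2-q=qs$.

For the first, let $X(t,x)=\sum_MM^{d+2}|U(t,x,M)|^4$. Then
$$|u|\lesssim\sum_MM\min\big\{A,(XM^{-d-2})^{1/4}\big\}\lesssim A(XA^{-4})^{\frac1{d+2}}.$$
Raise this to the power $d+2$ and integrate.
\end{proof}

\begin{definition}[Frames]
A frame is a sequence $(t_n,\lambda_n)$ in $\R\times2^\Z$. It acts on functions by
$$T_nu(t,x)=\lambda_nu(t_n+\lambda_n^2t,\lambda_nx).$$
Put
$$D\big((t,\lambda),(t',\lambda')\big)=\frac\lambda{\lambda'}+\frac{\lambda'}\lambda+\frac{|t-t'|}{\lambda\lambda'}.$$
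Two frames are orthogonal if $D\to\infty$ along them, and equivalent if $D$ stays bounded. A sequence $z_n$ of free solutions, bounded in $\Hs$, has the profile $\phi$ in a frame if $(T_nz_n)(0)\rightharpoonup\phi$ in $\Hs$.
\end{definition}

Along a subsequence, any two frames are either orthogonal or equivalent.

\begin{lemma}[Decoupling]\label{bessel}
If $z_n$ has the profiles $\phi^1,\dots,\phi^l$ in pairwise orthogonal frames, then
$$\sum_k\|\phi^k\|_{\Hs}^2\leq\liminf_n\|z_n(0)\|_{\Hs}^2.$$
\end{lemma}
\begin{proof}
We have $(T_n^kz_n)(0)=\Gamma_n^kz_n(0)$ with $\Gamma^k_n$ unitary on $\Hs$. For $k\neq k'$, the inner product of $(\Gamma_n^k)^{-1}\phi^k$ and $(\Gamma_n^{k'})^{-1}\phi^{k'}$ tends to zero. To see this, approximate the profiles by functions with Fourier transform in $C_c^\infty(\R^d\setminus\{0\})$. If the scales separate, the Fourier supports become disjoint. Otherwise the dispersive estimate applies. Now expand $\|z_n(0)-\sum_k(\Gamma_n^k)^{-1}\phi^k\|_{\Hs}^2\geq0$.
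\end{proof}

In the rest of this section, $u_n$ are radial solutions on compact intervals $J_n=[0,b_n]$ with
\begin{equation}\label{hyp}
\sup_{J_n}\|u_n\|_{\Hs}\leq A,\qquad S_{J_n}(u_n)=L.
\end{equation}
We extend $u_n$ continuously to $\R$ by the free flow.

\begin{lemma}[Nonlinear profiles]\label{weak}
Fix a frame. Along a subsequence, the endpoints of $J_n'=\lambda_n^{-2}(J_n-t_n)$ converge to limits $\tau_-\leq\tau_+$ in $[-\infty,\infty]$. Let $J=[\tau_-,\tau_+]\cap\R$. Along a further subsequence there is $\psi\in C([-\infty,\infty];\Hs)$ with the following properties.
\begin{itemize}
\item[\rm(a)] $e^{-i\tau_n\Delta}(T_nu_n)(\tau_n)\rightharpoonup\psi(\tau)$ whenever $\tau_n\to\tau\in[-\infty,\infty]$.
\item[\rm(b)] $v(t)=e^{it\Delta}\psi(t)$ is a radial solution of (\ref{nls}) on $J$ with $S_J(v)\leq L$, and $\psi$ is constant on $[-\infty,\tau_-]$ and on $[\tau_+,\infty]$.
\item[\rm(c)] $\inf\|\psi\|_{\Hs}\geq\min\{\eta_0,\frac12\sup\|\psi\|_{\Hs}\}$. If $\|\psi(-\infty)\|_{\Hs}<\eta_0$, then $\Sigma_J(v)\lesssim\|\psi(-\infty)\|_{\Hs}^4$.
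\end{itemize}
\end{lemma}
\begin{proof}
Let $\psi_n(t)=e^{-it\Delta}T_nu_n(t)$. Then
\begin{equation}\label{psin}
\psi_n(t_2)-\psi_n(t_1)=i\int_{t_1}^{t_2}e^{-it\Delta}1_{J_n'}F(T_nu_n)\,dt.
\end{equation}
By Theorem \ref{lwp}, for every $\phi\in\Hs$,
$$|\langle\psi_n(t_2)-\psi_n(t_1),\phi\rangle_{\Hs}|\leq C(A,L)\||\nabla|^se^{it\Delta}\phi\|_{L^q([t_1,t_2]\times\R^d)}.$$
By (\ref{str}), the functions $\langle\psi_n,\phi\rangle_{\Hs}$ are thus equicontinuous on the compact space $[-\infty,\infty]$. The Arzel\`a--Ascoli theorem and a diagonal argument give (a), with $\psi$ weakly continuous.

For each $t$, Rellich's theorem gives $T_nu_n(t)\to v(t)$ in $L^3_{loc}$. Hence $F(T_nu_n(t))\rightharpoonup F(v(t))$ in $L^{d/3}$. Testing (\ref{psin}) against Schwartz functions, we obtain the same formula for $\psi$, with $1_JF(v)$ in the integral. By lower semicontinuity, $S_J(v)\leq L$ and $|\nabla|^sv\in L^q(J\times\R^d)$. Now (\ref{str}) and (\ref{tri}) show that $\psi$ is strongly continuous on $[-\infty,\infty]$. This proves (b).

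Part (c) follows from the small data theory, the continuity of $\psi$ and Lemma \ref{size}.
\end{proof}

Part (a) has the following meaning. If $(\sigma_n-t_n)/\lambda_n^2\to\tau$, then the free solutions $e^{i(t-\sigma_n)\Delta}u_n(\sigma_n)$ have the profile $\psi(\tau)$. In particular, $e^{it\Delta}u_n(0)$ has the profile $\psi(-\infty)$. Also by (a), the limits $(v,J)$ in two equivalent frames differ, along a subsequence, by a time translation and a dyadic scaling.

\begin{theorem}[Decomposition of the scattering size]\label{dec}
Assume (\ref{hyp}). Along a subsequence there are finitely many pairwise orthogonal frames, with limits $(\psi^k,v^k,J^k)$ as in Lemma \ref{weak}, such that $\psi^k(-\infty)\neq0$ and
$$L\leq C(A)\Big(1+\sum_k\Sigma_{J^k}(v^k)\Big).$$
The constant $C(A)$ does not depend on $L$.
\end{theorem}
\begin{proof}
Let $U_n=M^{-1}P_Mu_n$ on $J_n\times\R^d\times2^\Z$. By Lemma \ref{size} and Theorem \ref{lwp}, we can choose $\eta=\eta(A,L)>0$ such that
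$$\int_{|U_n|\leq\eta}|U_n|^4d\nu\leq\eta^{4-q}\int|U_n|^qd\nu\leq1.$$
By (\ref{radb}), $M|x|\leq R_0(A,\eta)$ on the set $\Omega_n=\{|U_n|>\eta\}$.

We select the frames one at a time. We stop when there is $R$ with the following property: for large $n$, every $(t,x,M)\in\Omega_n$ satisfies $D((t,M^{-1}),(t_n^k,\lambda_n^k))\leq R$ for one of the frames already chosen.

If there is no such $R$, then along a subsequence there are points $(t_n,x_n,M_n)\in\Omega_n$ such that $(t_n,M_n^{-1})$ is orthogonal to all previous frames. We add this frame and apply Lemma \ref{weak}. We may assume $M_nx_n\to x_*$, and then $|P_1v(0,x_*)|\geq\eta$. Hence $\|\psi(-\infty)\|_{\Hs}\gtrsim\min\{\eta,\eta_0\}$ by Lemma \ref{weak}(c). Lemma \ref{bessel}, applied to $e^{it\Delta}u_n(0)$, shows that the selection stops after finitely many steps.

Now $\Omega_n$ is covered by one set for each frame. After rescaling by that frame, the set lies in a fixed set of finite $\nu$-measure. There the rescaled $U_n$ are bounded and converge pointwise to $M^{-1}P_Mv^k$. By dominated convergence,
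$$\limsup_n\Sigma_{J_n}(u_n)\leq1+\sum_k\Sigma_{J^k}(v^k).$$
The first bound of Lemma \ref{size} completes the proof.
\end{proof}

\section{Reduction to almost periodic solutions}
For $A\geq0$, let $\mathcal L(A)$ be the supremum of $S_I(u)$ over all radial solutions with $\sup_I\|u\|_{\Hs}\leq A$. This function is nondecreasing, and it is finite for $A\leq\eta_0$. Put
$$A_c=\sup\{A:\mathcal L(A)<\infty\}.$$
Theorem \ref{main} says that $A_c=\infty$. From now on we assume that $A_c<\infty$. A radial maximal-lifespan solution is called \emph{critical} if $\sup_I\|u\|_{\Hs}\leq A_c$ and it blows up in both time directions.

\begin{definition}[Almost periodic solutions]
Given a nonzero solution $u$, let $N(t)$ be a dyadic number at which $M\mapsto\beta_M(u(t))$ is maximal. One exists by (\ref{radb}). We call $u$ almost periodic if for each $\eta>0$ there is $C(\eta)$ such that
\begin{equation}\label{ap}
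\beta_M(u(t))\leq\eta\qquad\text{whenever}\quad\frac M{N(t)}+\frac{N(t)}M\geq C(\eta).
\end{equation}
\end{definition}

This is weaker than precompactness of the orbit in $\Hs$ modulo scaling, but it is all that we need.

\begin{theorem}\label{red}
Critical solutions exist. Each of them is almost periodic and satisfies, for all $t\in I$,
\begin{equation}\label{nw}
u(t)=-i\int_t^{\sup I}e^{i(t-t')\Delta}F(u(t'))\,dt'=i\int_{\inf I}^te^{i(t-t')\Delta}F(u(t'))\,dt'.
\end{equation}
The integrals are weak limits in $\Hs$.
\end{theorem}

\begin{proposition}[Palais--Smale condition]\label{ps}
Let $u_n$ be radial solutions on $I_n$ with $\limsup_n\sup_{I_n}\|u_n\|_{\Hs}\leq A_c$. Let $t_n\in I_n$ be such that the scattering sizes before and after $t_n$ both tend to infinity. Then along a subsequence there are a frame $(t_n,\lambda_n)$ and a critical solution $v$, with lifespan $I\ni0$, such that the following hold.
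\begin{itemize}
\item[\rm(i)] If $\tau_n\to\tau\in I$, then $t_n+\lambda_n^2\tau_n\in I_n$ for large $n$, and $T_nu_n(\tau_n)\rightharpoonup v(\tau)$.
\item[\rm(ii)] No subsequence of $e^{i(t-t_n)\Delta}u_n(t_n)$ has a nonzero profile in a frame orthogonal to $(t_n,\lambda_n)$.
\end{itemize}
\end{proposition}
\begin{proof}
We may take $t_n=0$. For any $L$ and large $n$, choose $J_n=[0,b_n]$ with $S_{J_n}(u_n)=L$. Then (\ref{hyp}) holds with $A=A_c+1$.

\emph{Step 1. No subsequence of $e^{it\Delta}u_n(0)$ has nonzero profiles in two orthogonal frames.} Suppose that orthogonal frames $\mathcal O$ and $\mathcal O'$ carry profiles of norm at least $\delta\in(0,\eta_0]$. Fix $L$, apply Theorem \ref{dec}, and apply Lemma \ref{weak} to $\mathcal O$ and $\mathcal O'$. By Lemma \ref{weak}(c), the limits $\psi$ and $\psi'$ in these two frames have norm at least $\delta/2$ at all times.

Along a subsequence, the $k$-th frame of Theorem \ref{dec} is orthogonal to one of $\mathcal O,\mathcal O'$. Given $\tau\in J^k$, pick $\sigma_n\in J_n$ with $(\sigma_n-t_n^k)/(\lambda_n^k)^2\to\tau$. Lemma \ref{bessel}, applied to a subsequence of $e^{i(t-\sigma_n)\Delta}u_n(\sigma_n)$, gives
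$$\|v^k(\tau)\|_{\Hs}^2\leq A_c^2-\delta^2/4.$$
By the definition of $A_c$, the size $S_{J^k}(v^k)$ is bounded by a constant independent of $k$ and $L$. The same is then true of $\Sigma_{J^k}(v^k)$. Together with Lemma \ref{weak}(c), this yields
$$\Sigma_{J^k}(v^k)\leq C(\delta,A_c)\|\psi^k(-\infty)\|_{\Hs}^2.$$
Summing with Lemma \ref{bessel}, we get $L\leq C(A)(1+C(\delta,A_c)A_c^2)$. This is false for large $L$.

\emph{Step 2. The remaining profile is critical.} Theorem \ref{dec} with $L>C(A)$ gives a subsequence and a frame $\mathcal O=(t_n^*,\lambda_n)$ in which $e^{it\Delta}u_n(0)$ has a nonzero profile. We keep this subsequence, and we assume that $-t_n^*/\lambda_n^2\to\tau_-\in[-\infty,\infty]$.

Apply Theorem \ref{dec} for each integer $L>C(A)$, and take a diagonal subsequence. By Step 1, each decomposition consists of a single frame, equivalent to $\mathcal O$. So the limit $(v^L,J^L)$ in the frame $\mathcal O$ satisfies
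\begin{equation}\label{big}
\Sigma_{J^L}(v^L)\geq L/C(A)-1>0.
\end{equation}
In particular $J^L$ is nonempty, so $\tau_-\neq+\infty$. The same argument for $\bar u_n(-t)$ shows that $\tau_-\neq-\infty$. Passing to an equivalent frame, we may take $t_n^*=0$.

Now $T_nu_n(0)\rightharpoonup\phi\neq0$, and every $J^L$ has left endpoint $0$. By uniqueness, each $v^L$ is a restriction of the maximal-lifespan solution $v$ with $v(0)=\phi$. By (\ref{big}), Lemma \ref{size} and Theorem \ref{lwp}, $v$ blows up forward in time, and the intervals $J^L$ exhaust $[0,\sup I)$. The same holds backward in time.

Lemma \ref{weak}(a) now gives (i), and lower semicontinuity gives $\sup_I\|v\|_{\Hs}\leq A_c$. Statement (ii) follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Since $\mathcal L(A_c+\frac1n)=\infty$, there are solutions and times that satisfy the hypotheses of Proposition \ref{ps}. So a critical solution $u$ exists. The proposition also applies to $u_n=u$ with any times $t_n\in I$. Let $(t_n,\lambda_n)$ and $v$ be the resulting frame and limit.

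Suppose that $\beta_{M_n}(u(t_n))\geq\eta>0$. By (\ref{radb}), the function $|u_{M_n}(t_n)|$ attains its maximum at a point with $M_n|x|\leq C(\eta,A_c)$. Hence the frame $(t_n,M_n^{-1})$ carries a nonzero profile along every subsequence on which the weak limit exists. By (ii), $M_n\lambda_n$ stays between two positive constants.

This applies in particular to $M_n=N(t_n)$, because
$$\liminf_n\beta_{N(t_n)}(u(t_n))\geq\sup_M\beta_M(v(0))>0.$$
So any sequence with $\beta_{M_n}(u(t_n))\geq\eta$ has a subsequence on which $M_n/N(t_n)$ stays between two positive constants. This proves (\ref{ap}). It also shows that
\begin{equation}\label{lam}
\text{when }u_n=u,\text{ one may take }\lambda_n=N(t_n)^{-1}\text{ in Proposition \ref{ps}.}
\end{equation}

Finally, let $t_n\to\sup I$ and suppose that $e^{-it_n\Delta}u(t_n)\rightharpoonup u_+\neq0$. Then $u_+$ is the profile of $e^{i(t-t_n)\Delta}u(t_n)$ in the constant frame $(0,1)$. By (ii), along a subsequence $\lambda_n$ is constant and $t_n$ is bounded. Thus $\sup I<\infty$. But by (i), $t_n+\lambda_n^2\tau\in I$ for some fixed $\tau>0$ and all large $n$, which is impossible.

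Therefore $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\sup I$. The same holds as $t\to\inf I$, and Duhamel's formula gives (\ref{nw}).
\end{proof}

\section{Two enemies}
The selection below is a short form of the one in \cite{KV1,MXZ}. Solitons and low-to-high frequency cascades both fall under the second scenario.

\begin{theorem}[Two scenarios for blowup]\label{two}
There is a critical solution of one of the following types.
\begin{itemize}
\item[\rm I.] {\rm(Finite time blowup.)} One endpoint of $I$ is finite.
\item[\rm II.] {\rm(No escape to low frequencies.)} We have $I=\R$ and
\begin{equation}\label{low}
\lim_{M\to0}\ \sup_{t\in\R}\beta_M(u(t))=0.
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
Assume that all critical solutions are global, and let $u$ be one of them. We first claim that for each $n$ there is $K_n$ with
\begin{equation}\label{lc}
N(t')\leq K_nN(t)\qquad\text{whenever}\quad|t'-t|\leq nN(t)^{-2}.
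\end{equation}
Otherwise there are $t_l,t_l'$ such that $\tau_l=(t_l'-t_l)N(t_l)^2\to\tau\in\R$ and $N(t_l')/N(t_l)\to\infty$. By Proposition \ref{ps} and (\ref{lam}), $T_lu(\tau_l)\rightharpoonup v(\tau)$, where $v$ is critical and hence global. By (\ref{ap}), $\beta_M(T_lu(\tau_l))\to0$ for each $M$. So $v(\tau)=0$, a contradiction.

Next we claim that for each $n$ there is $t_n$ with
\begin{equation}\label{sel}
N(t)\geq N(t_n)\qquad\text{whenever}\quad|t-t_n|\leq nN(t_n)^{-2}.
\end{equation}
If this fails for some $n$, we can choose $\sigma_0,\sigma_1,\dots$ with
$$N(\sigma_{l+1})\leq\tfrac12N(\sigma_l),\qquad|\sigma_{l+1}-\sigma_l|\leq nN(\sigma_l)^{-2}.$$
Summing a geometric series gives $|\sigma_l-\sigma_0|\leq nN(\sigma_l)^{-2}$. On the other hand $N(\sigma_0)\geq2^lN(\sigma_l)$. For large $l$ this contradicts (\ref{lc}).

Apply Proposition \ref{ps} at the times $t_n$, with $\lambda_n=N(t_n)^{-1}$, and let $v$ be the limit. It is critical, hence global. By (\ref{ap}) and (\ref{sel}), $\beta_M(T_nu(t))\leq\eta$ for $|t|\leq n$ and $M\leq C(\eta)^{-1}$. This bound passes to the weak limit, so $v$ satisfies (\ref{low}).
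\end{proof}

\section{Kill the enemies}
We use two elementary facts. First, $P_NF(u_{\leq N/8})=0$, so
\begin{equation}\label{para}
P_NF(u)=P_NG,\qquad|G|\lesssim|u_{>N/8}|^3+|u_{>N/8}||u_{\leq N/8}|^2.
\end{equation}
Second, a solution that is bounded in $H^s$ has $u_t\in L^\infty_tL^2_x$, and hence $\|u(t)\|_2$ is constant.

\begin{theorem}[No finite time blowup]\label{finite}
Every critical solution is global.
\end{theorem}
\begin{proof}
By time reversal, it suffices to exclude $T=\sup I<\infty$. Fix $t_0\in I$ and let $t\in[t_0,T)$. By (\ref{para}) and H\"older's inequality,
$$\|G\|_{\frac{2d}{d+4}}\lesssim\|u_{>N/8}\|_2\|u\|_d^2.$$
So (\ref{nw}) and Bernstein's inequality give
\begin{equation}\label{ft}
\|u_N(t)\|_2\lesssim N^2(T-t)\sup_{[t_0,T)}\|u_{>N/8}\|_2.
\end{equation}
Suppose that $\sup_{[t_0,T)}\|u_{>N}\|_2\lesssim N^{-\theta}$ for $N\leq1$, as is the case for $\theta=s$. Summing (\ref{ft}) over dyadic frequencies gives the same bound with $\max\{\theta-1,0\}$ in place of $\theta$. After finitely many steps we find that $u\in L^\infty([t_0,T);L^2)$.

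Now (\ref{ft}) yields
$$\|u(t)\|_2\lesssim N^2(T-t)+N^{-s}\qquad\text{for all }N.$$
Thus $\|u(t)\|_2\to0$ as $t\to T$. Conservation of mass forces $u=0$, a contradiction.
\end{proof}

To apply Theorem \ref{mor} in the second scenario, we need finite mass. Let
$$\ell=\frac{6d}{d+5}\in(3,d),\qquad f(t)=\|u(t)\|_\ell^3=\|F(u(t))\|_{\frac{2d}{d+5}}.$$

\begin{lemma}[Finite mass]\label{neg}
Let $u$ be a global critical solution that satisfies (\ref{low}). Then $f$ is bounded, and
\begin{equation}\label{dd}
\|u_N(t)\|_2^2\lesssim\int_{-\infty}^t\int_t^\infty\min\{N^5,|t''-t'|^{-5/2}\}f(t')f(t'')\,dt''dt'\lesssim N.
\end{equation}
In particular, $u$ is bounded in $H^s$.
\end{lemma}
\begin{proof}
Set
$$p=\frac{2d}{d-3},\qquad\sigma=\frac{d-3}2,\qquad\alpha_N=N^{\sigma-1}\sup_t\|u_N(t)\|_p.$$
By Bernstein's inequality, $\alpha_N\lesssim1$. Interpolating (\ref{low}) with $\|u_N\|_2\lesssim N^{-s}$ shows that $\alpha_N\to0$ as $N\to0$.

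By (\ref{nw}), (\ref{para}) and (\ref{disp}) with $\gamma=\frac32$,
$$\alpha_N\lesssim N^\sigma\sup_t\|G\|_{p'}\lesssim N^\sigma\sup_t\big(\|u_{>N/8}\|_{3p'}^3+\|u_{>N/8}\|_2\|u_{\leq N/8}\|_{4d/3}^2\big).$$
For $d\geq6$, both $3p'$ and $4d/3$ are at least $p$. Hence
$$\|u_M\|_{3p'}\lesssim M^{-\sigma/3}\alpha_M,\qquad\|u_M\|_{4d/3}\lesssim M^{1/4}\alpha_M.$$
Since $\sigma-s=-\frac12$, we obtain
\begin{equation}\label{rec}
\alpha_N\lesssim\Big(\sum_{M>N/8}(N/M)^{\sigma/3}\alpha_M\Big)^3+\Big(\sum_{M\leq N/8}(M/N)^{1/4}\alpha_M\Big)^2.
\end{equation}

For $\delta>0$ let $X_\delta=\sup_M\alpha_M/(M^{\sigma/4}+\delta)$, which is finite. Each of the two sums in (\ref{rec}) is $O(X_\delta(N^{\sigma/4}+\delta))$, and each tends to zero as $N\to0$. So there is $N_0$, independent of $\delta$, such that
$$\alpha_N\leq\tfrac12X_\delta(N^{\sigma/4}+\delta)\qquad\text{for }N\leq N_0.$$
It follows that $X_\delta\lesssim N_0^{-\sigma/4}$. Letting $\delta\to0$ gives $\alpha_N\lesssim N^{\sigma/4}$. Inserting this in (\ref{rec}) gives $\alpha_N\lesssim\min\{1,N^{\sigma/2}\}$, and one more insertion gives $\alpha_N\lesssim N^\sigma$. In other words,
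$$\sup_t\|u_N(t)\|_p\lesssim N.$$

If $d\geq7$, then $\ell\geq p$, so $\|u_N\|_\ell\lesssim N$ for $N\leq1$. If $d=6$, then $p=4$ and $\ell=\frac{36}{11}$, so
$$\|u_N\|_\ell\leq\|u_N\|_4^{7/9}\|u_N\|_2^{2/9}\lesssim N^{1/3}.$$
For $N\geq1$ we have $\|u_N\|_\ell\lesssim N^{1-d/\ell}$, which is summable. Hence $f$ is bounded.

We finish with the double Duhamel argument of \cite{CKSTT,KV1,T1}. In $\langle u_N(t),u_N(t)\rangle_{L^2}$, insert the backward formula from (\ref{nw}) in one factor and then the forward formula in the other. The frequency localization allows us to take the two weak limits in turn. Then (\ref{disp}) with $\gamma=\frac52$ gives the first inequality in (\ref{dd}). The second follows from
$$\int_0^\infty\tau\min\{N^5,\tau^{-5/2}\}\,d\tau\sim N.\qedhere$$
\end{proof}

\begin{theorem}[Absence of solitons and cascades]\label{last}
No global critical solution satisfies (\ref{low}).
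\end{theorem}
\begin{proof}
Let $u$ be such a solution. By Lemma \ref{neg} it is bounded in $H^s$. The scaling $\lambda u(\lambda^2t,\lambda x)$ multiplies $\|u\|_2$ by $\lambda^{1-d/2}$ and $\|\nabla u\|_2$ by $\lambda^{2-d/2}$. Taking $\lambda$ large and dyadic, we may assume that $\sup_t\|u\|_{H^1}\leq\varepsilon_0$. Theorem \ref{mor} then gives, for every $\delta\in(0,1)$,
\begin{equation}\label{led}
\int_\R\int_{\delta\leq r\leq1/\delta}|u|^2\,dx\,dt<\infty.
\end{equation}

By H\"older's inequality and (\ref{strauss}), uniformly in $t$,
$$\|u\|_{L^\ell(r\leq\delta)}\lesssim\delta^{\frac d\ell-1},\qquad\|u\|_{L^\ell(r\geq1/\delta)}\lesssim\delta^{(d-1)(\frac12-\frac1\ell)}.$$
On the remaining annulus we interpolate between $L^2$ and $L^d$ and use (\ref{led}). Letting first $t\to\infty$ and then $\delta\to0$, we find that for every $T>0$,
$$\lim_{t\to\infty}\int_{t-T}^{t+T}f(t')\,dt'=0.$$

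In the double integral in (\ref{dd}), the region $t''-t'>T$ contributes $O(T^{-1/2})$. The rest is at most $N^5(\int_{t-T}^{t+T}f)^2$. Therefore $\|u_N(t)\|_2\to0$ as $t\to\infty$, for each $N$. We also have the summable bound $\|u_N(t)\|_2\lesssim\min\{N^{1/2},N^{-s}\}$. Hence $\|u(t)\|_2\to0$. Conservation of mass gives $u=0$, which contradicts the fact that $u$ blows up.
\end{proof}

Theorems \ref{finite} and \ref{last} exclude both scenarios of Theorem \ref{two}. Hence $A_c=\infty$, and Theorem \ref{main} is proved.

\end{document}
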